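# The Iosevich–Sawyer conjecture on maximal averages: counterexamples, and a proof for analytic hypersurfaces when $p>d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iosevich and Sawyer conjectured that, for $p>2$, the maximal average over a smooth hypersurface $S\subset\mathbb R^d$ is bounded on $L^p$ whenever $\operatorname{dist}(\cdot,H)^{-1/p}$ is locally integrable on $S$ for every hyperplane $H$ missing the origin. We disprove this in every dimension $d\ge3$. For $d\ge5$ it fails for every $p>2$, and for $d\ge6$ it fails for graphs of polynomials. In the other direction, we prove the conjecture for all real-analytic hypersurfaces when $p>d$. For $d\ge 6$ this threshold cannot be lowered to $d-4$. We also prove the Stein–Iosevich–Sawyer conjecture for all smooth hypersurfaces and all Fourier decay rates $q\le1/d$.

## 1. Introduction

Let $d\ge3$. For a finite, compactly supported measure $\nu\ge0$ on $\mathbb R^d$, put
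$$\mathcal A^\nu_tf(x)=\int f(x-ty)\,d\nu(y),\qquad M_\nu f=\sup_{t>0}|\mathcal A_t^\nu f|.$$
Bounds for $M_\nu$ are understood for $f\in C_c$. They extend to lower semicontinuous $f\ge0$ by monotone convergence. All exponents $p$ are finite.

Let $S$ be a smooth hypersurface and $\sigma=\psi\,dS$, with $0\le\psi\in C_c^\infty(S)$. A point of $S$ is *transversal* if its affine tangent plane misses the origin, and $S$ is transversal if all its points are. Iosevich and Sawyer [IS1] showed that if $M_\sigma$ is bounded on $L^p$ for all $\psi$, then
$$\operatorname{dist}(\cdot,H)^{-1/p}\in L^1_{\rm loc}(S)\quad\text{for every affine hyperplane }H\not\ni0.\tag{$H_p$}$$
The following are Conjectures 1 and 2 of [IS2]. The case $q=1/2$ of the second is due to Stein.

**Conjecture A.** If $p>2$ and $(H_p)$ holds, then $M_\sigma$ is bounded on $L^p$.

**Conjecture B.** If $|\widehat\sigma(\xi)|\lesssim|\xi|^{-q}$ with $0<q\le1/2$, then $M_\sigma$ is bounded on $L^p$ for $p>1/q$.

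### Previous results

- Both conjectures hold for convex hypersurfaces of finite line type [IS2].
- For transversal surfaces in $\mathbb R^3$, Ikromov, Kempe and Müller [IKM] proved Conjecture B. They proved Conjecture A for analytic surfaces, and for smooth surfaces except at one critical exponent, which they left open.
- S. Oh [O] proved Conjecture B for $q=1/2$ in all dimensions. For $q<1/2$ he obtained boundedness for sufficiently large $p$.
- Lee, Lee, Oh and Oh [LLOO] proved boundedness for all $p>2$ near non-transversal points of analytic hypersurfaces. This completed Conjecture A for analytic surfaces in $\mathbb R^3$.

For $d\ge4$, Conjecture A and the case $q<1/2$ of Conjecture B were, to my knowledge, known only for special classes of hypersurfaces; see for instance [G3, IT].

### New results

**Theorem 1.** In each of the following cases there is a smooth transversal hypersurface of finite type in $\mathbb R^d$ that satisfies $(H_p)$ and for which some $M_\sigma$ is unbounded on $L^p$:

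- (a) $d\ge5$ and any $p>2$;
- (b) $d=4$ and any integer $p\ge3$;
- (c) $d=3$ and any even integer $p\ge4$.

**Theorem 2.** Let $d\ge6$, and let $N$ be an integer with $d-1\le N<(d^2-4d+1)/2$. Let $S$ be the graph of $1+\phi$ over a small ball about $0\in\mathbb R^{d-1}$, where
$$\phi(s,y_2,\dots,y_{d-1})=2s^{2dN}+\Big(\sum_{j=2}^{d-1}(y_j-s^j)^2-s^{2d}\Big)^N .$$
Put
$$p_0=\frac{2dN}{(d-1)^2},\qquad p_1=\frac{2dN+1}{(d-1)^2+\frac1N+\frac1d}.$$
Then $2<p_0<p_1$, and $(H_p)$ holds for all $p>p_0$. If $\psi(e_d)>0$, then $M_\sigma$ is unbounded on $L^p$ for $p<p_1$. For the largest admissible $N$ one has $p_0>d-4$.

The positive results hold in any codimension. Call $\sigma$ a *smooth measure* if it is a finite sum of push-forwards $\Gamma_*(\psi\,dy)$, where $0\le\psi\in C_c^\infty(\mathbb R^k)$ and $\Gamma$ is a smooth map into $\mathbb R^d$.

**Theorem 3.** Let $\sigma$ be a smooth measure and $q>0$. Suppose that
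$$\sigma\{x:\operatorname{dist}(x,H)\le\delta\}\le C\delta^q\quad\text{for all hyperplanes $H$ and all }\delta>0.\tag{$S_q$}$$
Then $M_\sigma$ is bounded on $L^p(\mathbb R^d)$ for $p>\max(d,1/q)$.

**Corollary 4.** In every dimension $d\ge3$:

- (a) Conjecture B holds for all smooth hypersurfaces when $q\le1/d$.
- (b) Conjecture A holds for all real-analytic hypersurfaces when $p>d$.

I do not settle Conjecture B for $1/d<q<1/2$. Nor do I settle the analytic case of Conjecture A for $d=4,5$ and $2<p\le d$.

### Method

The starting point is Greenblatt's work [G1, G2] on Sobolev smoothing for Radon transforms. He cuts an analytic hypersurface into pieces according to their distance from certain hyperplanes. At its own scale, each piece is no more degenerate than a curve of type $d$, whatever the singularity. Thin pieces cause a loss, which is paid for by their small measure.

Theorem 5 below is a physical-space version of this idea, valid for all smooth measures. It reduces Theorem 3 to the maximal theorem for nondegenerate curves, recently proved for $p>d$ by Gan, Oh and Shin [GOS]. Using only the earlier theorem of Ko, Lee and Oh [KLO], the same proof works with $2d-2$ in place of the threshold $d$.

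Theorem 2 comes from building a surface on which the order of contact $d$ in Greenblatt's argument is attained. The counterexamples for $d\ge4$ also use a real sphere collapsing to a point. This is in the spirit of Varchenko's example [V] showing that the oscillation index is not semicontinuous.

## 2. Counterexamples

In this section $S$ is the graph $x_d=1+\phi(x')$ over a small ball about $0$, with $\phi\ge\phi(0)=0$. Such a graph is transversal. We assume $\psi(e_d)>0$ and write $x'=(s,y)\in\mathbb R\times\mathbb R^{d-2}$.

The first lemma is the standard slab test. Its constant does not depend on the hyperplane, a point also used in [LLOO].

**Lemma 2.1.** Suppose $M_\sigma$ is bounded on $L^p$. There are a neighbourhood $U$ of $0$ and a constant $C$ such that
$$\int_UG(\phi-\ell)\,dx'\le C\|G\|_{L^p(\mathbb R)}$$
for every affine function $\ell$ with $|\ell(0)|\le1/2$ and every even, lower semicontinuous $G\ge0$ that is nonincreasing on $[0,\infty)$.

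*Proof.* Write $\ell(x')=a_0+a\cdot x'$ and take $f(x)=G((x_d-a\cdot x')/4)\mathbf 1_{|x'|<5}$. Then $\|f\|_p\lesssim\|G\|_p$.

The set where $|x'|<1$ and $1\le x_d-a\cdot x'\le2$ has measure independent of $\ell$. For $x$ in this set, let $t=(x_d-a\cdot x')/(1+a_0)\in(0,4]$. For $|z|<1$,
$$f\big(x-t(z,1+\phi(z))\big)=G\big(\tfrac t4(\phi-\ell)(z)\big)\ge G\big((\phi-\ell)(z)\big).$$
Integrate over a neighbourhood $U$ on which the density of $\sigma$ is bounded below. ∎

**Lemma 2.2.** Suppose $D^2\phi(x')\ne0$ for $x'\neq0$. If $p>2$ and $\phi^{-1/p}$ is integrable near $0$, then $(H_p)$ holds.

*Proof.* Local integrability is clear near any point where $H$ is not tangent to $S$. Near a point where $D^2\phi\ne0$, some second directional derivative of $\phi$ is bounded away from zero. There $|\{|\phi-\ell|<\delta\}|\lesssim\delta^{1/2}$ for every affine $\ell$, which suffices because $p>2$. The remaining case is the tangent plane $x_d=1$ at $x'=0$, and it is covered by the hypothesis. ∎

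**Lemma 2.3.** Let $d\ge4$ and $N\ge3$. Let
$$\phi(s,y)=h(s)+(|u|^2-g(s))^N,\qquad u=y-m(s),\tag{2.1}$$
where $g,h,m$ are smooth and vanish at $0$. Suppose that $h\ge2g^N$, and that $g>0$ and $h''>0$ for $s\ne0$. Then $D^2\phi\neq0$ away from the origin, and
$$\phi\ge3^{-N}(|u|^2+g(s))^N.\tag{2.2}$$

*Proof.* Put $w=|u|^2-g$. If $w\ne0$, then $D_y^2\phi$ has the eigenvalue $2Nw^{N-1}\neq0$ on $u^\perp$. This space is nontrivial since $d-2\ge2$. If $w=0$ at a point other than the origin, then $s\ne0$ and $D^2(w^N)=0$, so $\partial_s^2\phi=h''(s)>0$.

For (2.2), note that $\phi\ge g^N$ when $|u|^2\le2g$, and that $w\ge(|u|^2+g)/3$ when $|u|^2\ge2g$. ∎

### Proof of Theorem 1

Let $N=\lceil p\rceil\ge3$. Take a smooth $\zeta$ with $0\le\zeta\le1$ that is positive exactly on $(2/3,3/2)$. Define $h$ by $h(0)=h'(0)=0$ and
$$h''(s)=\sum_{j\ge1}\varepsilon_j\,\zeta(2^j|s|).$$
For even $j$, set $\varepsilon_j=2^{-j^2}$. For odd $j$, the numbers $0<\varepsilon_j\le2^{-j^2}$ are chosen below. Then $h$ is smooth, and $h''>0$ for $0<|s|<3/4$. The even terms alone give
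$$h(s)\ge\exp\big(-C\log^2(1/|s|)\big)\quad\text{for small }s\ne0.\tag{2.3}$$

For $d\ge4$, define $\phi$ by (2.1) with $m=0$ and $g(s)=\exp(-|s|^{-1/2})$. By (2.3), Lemma 2.3 applies near $0$. For $d=3$, let $\phi=h(s)+y^N$, where $N$ is even. In every case $D^2\phi\ne0$ away from the origin, and $\phi$ is of finite type.

*Condition $(H_p)$ holds.* In cases (a) and (b) we have $2N/p\le d-2$; for (a), this follows from $2N/3\le N-1<p$. By (2.2),
$$\iint\phi^{-1/p}\,dy\,ds\lesssim\iint(|y|^2+g(s))^{-(d-2)/2}\,dy\,ds\lesssim\int\log\frac1{g(s)}\,ds<\infty .$$
In case (c), the integral is $\lesssim\int\log(1/h(s))\,ds$, which is finite by (2.3). Now apply Lemma 2.2.

*The operator is unbounded.* Suppose $M_\sigma$ is bounded on $L^p$. By interpolation with $L^\infty$, it is bounded on $L^N$.

On $I_j=2^{-j}[3/4,4/3]$ we have $0\le h''\le\varepsilon_j$. So the tangent line $\ell_j(s)$ to $h$ at $2^{-j}$ satisfies $|h-\ell_j|\le\varepsilon_j$ on $I_j$. Also $\ell_j(0)\to0$. Let
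$$G_j(v)=(\varepsilon_j+|v|)^{-1/N}\mathbf 1_{|v|<1},\qquad\text{so that}\quad\|G_j\|_N\lesssim(\log(1/\varepsilon_j))^{1/N}.$$
Write $\phi-h=w^N$, with $w=|y|^2-g(s)$ or $w=y$. For large $j$, the function $w$ vanishes on a smooth hypersurface inside $I_j\times\{|y|<2^{-j}\}$. Hence
$$\int_{I_j}\int_{|y|<2^{-j}}G_j(\phi-\ell_j)\ \ge\ \int_{I_j}\int_{|y|<2^{-j}}(2\varepsilon_j+|w|^N)^{-1/N}\ \ge\ c_j\log(1/\varepsilon_j),$$
where $c_j>0$ does not depend on the sequence $(\varepsilon_i)$. For large odd $j$, choose $\varepsilon_j$ so small that $c_j(\log(1/\varepsilon_j))^{1-1/N}\ge j$. This contradicts Lemma 2.1. ∎

### Proof of Theorem 2

The bound $N\ge d-1$ gives $p_0>2$. The inequality $p_1>p_0$ is equivalent to $(d-1)^2>2(d+N)$, which is the upper bound on $N$. The largest admissible $N$ satisfies $2N\ge d^2-4d-1$, and this gives $p_0>d-4$.

Put $a=2dN$. Lemma 2.3 applies with $h=2s^a$, $g=s^{2d}$ and $u_j=y_j-s^j$. The set where $|u|^2+s^{2d}\le r^{2d}$ has measure $\approx r^{1+d(d-2)}=r^{(d-1)^2}$. By (2.2) and a dyadic sum, $\phi^{-1/p}$ is integrable when $a/p<(d-1)^2$. Thus $(H_p)$ holds for $p>p_0$.

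For small $r>0$, let $P_r$ be the Taylor polynomial of degree $d-1$ of $2s^a$ at $s=r$. It has the form $P_r(s)=\sum_{j=0}^{d-1}c_jr^{a-j}s^j$, with $c_j$ independent of $r$. Define the affine function
$$\ell_r(s,y)=c_0r^a+c_1r^{a-1}s+\sum_{j=2}^{d-1}c_jr^{a-j}y_j .$$
Then
$$\phi-\ell_r=\big(2s^a-P_r(s)\big)+(|u|^2-s^{2d})^N-\sum_{j=2}^{d-1}c_jr^{a-j}u_j .$$
Consider the set
$$E_r=\big\{|s-r|\le r^{1+1/d},\ \ \big||u|-s^d\big|\le r^{d+1/N}\big\}.$$
On $E_r$ the three terms are, respectively,
$$O(r^{a-d}r^{d+1}),\qquad O\big((r^{2d+1/N})^N\big),\qquad O(r^{a-d+1}r^d).$$
Each of these is $O(r^{a+1})$. Moreover
$$|E_r|\approx r^{1+1/d}\,r^{d(d-2)+1/N}=r^{(a+1)/p_1}.$$
If $M_\sigma$ is bounded on $L^p$, Lemma 2.1 with $G=\mathbf 1_{(-Cr^{a+1},\,Cr^{a+1})}$ gives $|E_r|\lesssim r^{(a+1)/p}$. Letting $r\to0$ gives $p\ge p_1$. ∎

**Remark (closed hypersurfaces).** Conjecture A also fails for smooth closed hypersurfaces with $\psi\equiv1$. Extend a small piece of any of the graphs above to a smooth radial graph over the unit sphere. Vanishing of the second fundamental form is a condition of codimension $d(d-1)/2>d-1$ on 2-jets. By Thom's transversality theorem, a small perturbation away from $e_d$ leaves $e_d$ as the only point where it vanishes. The proofs then apply unchanged.

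## 3. Dominating a smooth measure by nondegenerate curves

Fix $0\le\chi\in C_c^\infty(-1,1)$ with $\int\chi=1$. For a curve $\gamma:[-1,1]\to\mathbb R^d$, put $\mu_\gamma=\gamma_*(\chi\,ds)$. Let
$$\gamma_\circ(s)=\Big(s,\frac{s^2}{2!},\dots,\frac{s^d}{d!}\Big),\qquad\mathcal N(J,\varepsilon_0)=\{\gamma\in C^J:\|\gamma-\gamma_\circ\|_{C^J[-1,1]}<\varepsilon_0\}.$$

**Theorem 5.** Let $\sigma$ be a smooth measure satisfying $(S_q)$. Let $0<\theta<q$, $J\ge3d+1$ and $\varepsilon_0>0$. Then
$$\sigma\le\int_\Omega\mu_{\,b_\alpha+L_\alpha\gamma_\alpha}\,d\pi(\alpha),\qquad\int_\Omega(1+\|L_\alpha^{-1}\|)^\theta\,d\pi(\alpha)<\infty,$$
for some measure space $(\Omega,\pi)$ and measurable families $\gamma_\alpha\in\mathcal N(J,\varepsilon_0)$, $L_\alpha\in GL_d(\mathbb R)$ and $b_\alpha\in\mathbb R^d$, with $\sup_\alpha|b_\alpha|<\infty$.

Let $Q=(0,1)^k$, with centre $z_*$, and write $\|F\|_r=\max_{|\alpha|\le r}\sup_Q|\partial^\alpha F|$. The integer $r\ge J+1$ is chosen at the end. In Lemmas 3.1–3.3, constants $C$ depend only on $k,d,r$.

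The iteration is modelled on Yomdin's volume growth argument [Y]. It uses the following theorem.

**Yomdin–Gromov lemma** ([Gr]; see [B, PW] for full proofs). *Let $X\subset Q$ be a semialgebraic set of dimension $k$. Then $X$ is covered by the images of finitely many semialgebraic $C^{r+1}$ maps $\Psi:Q\to X$ whose derivatives of orders $1,\dots,r+1$ are bounded by $1$. The number and the complexity of these maps are bounded in terms of $k$, $r$ and the complexity of $X$.*

### 3.1. Torsion

For $F\in C^d(Q;\mathbb R^d)$ and $y\in Q$, define
$$T_F(y)=\max_c\big|\det\big((F\circ c)'(0),\dots,(F\circ c)^{(d)}(0)\big)\big|.$$
The maximum is over curves with $c(0)=y$ and $|c^{(j)}(0)|\le1$ for $1\le j\le d$. Only the $d$-jet of $c$ matters, so $c$ may be taken to be a polynomial of degree at most $d$. We use two properties.

- **(T1)** If the $d$-jets of $F$ and $P$ at $y$ are bounded by $C$ and differ by at most $\delta$, then $|T_F(y)-T_P(y)|\le C'\delta$.
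- **(T2)** If $\varphi:Q\to Q$ and $\|\varphi\|_d\le C$, then $T_{F\circ\varphi}\le C'\,T_F\circ\varphi$.

Property (T1) holds because the determinant is a polynomial in the jets. For (T2), use the curve $\varphi(c(s/C''))$ with $C''$ large.

**Lemma 3.1.** Let $P:Q\to\mathbb R^d$ be a polynomial map of degree less than $r$, with $T_P\le\delta^d$ on $Q$. Then there is a unit vector $e$ with $\|e\cdot(P-P(z_*))\|_r\le C\delta$.

*Proof.* Every polynomial curve $\gamma$ of degree at most $rd$ satisfies
$$\big|\det\big(\gamma(i/d)-\gamma(0)\big)_{i=1}^d\big|\le C\max_{[0,1]}|\det(\gamma',\dots,\gamma^{(d)})|.\tag{3.1}$$
Indeed, the left side vanishes if the components of $\gamma'$ are linearly dependent. Otherwise we may assume that they are orthonormal in $L^2[0,1]$, since both sides scale in the same way under $GL_d$. Linearly independent polynomials have a nonzero Wronskian, so (3.1) follows by compactness.

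Let $Q'$ be a small closed cube centred at $z_*$. Given $z_1,\dots,z_d\in Q'$, let $c$ be the Lagrange interpolant with $c(0)=z_*$ and $c(i/d)=z_i$. If $Q'$ is small enough, then $c([0,1])\subset Q$ and $|c^{(j)}|\le1$ on $[0,1]$ for $1\le j\le d$. Applying (3.1) to $P\circ c$ shows that any $d$ vectors in $Y=P(Q')-P(z_*)$ have determinant $O(\delta^d)$.

Choose $w_1,\dots,w_d\in Y$ successively, each at maximal distance from the span of its predecessors. These distances are nonincreasing and their product is $O(\delta^d)$, so the last one is $O(\delta)$. Take a unit vector $e\perp w_1,\dots,w_{d-1}$. Then $|e\cdot(P-P(z_*))|\le C\delta$ on $Q'$. Equivalence of norms on polynomials of degree less than $r$ finishes the proof. ∎

### 3.2. One step

Call $(F,\omega)$ a *normalized pair* if $F:Q\to\mathbb R^d$ and $\omega:Q\to\mathbb R$ are $C^r$, with $\|F\|_r\le1$ and $\|\omega\|_r\le1$. Write $[F,\omega]=F_*(|\omega|\,dy)$.

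Let $\tau$ be the reciprocal of a sufficiently large integer, depending only on $k,d,r$. Put
$$\rho=\tau^{r/d-2},\qquad\mathcal G_F=\{y\in Q:T_F(y)>\tau^{r-d}\}.$$
The next lemma shows that the part of the measure with small torsion lies in a few thin slabs.

**Lemma 3.2.** Let $(F,\omega)$ be normalized. There are at most $\tau^{-2k-1}$ normalized pairs $(F_i,\omega_i)$, and affine maps $A_i$ with linear parts $L_i$, such that
$$\|L_i\|\le1,\qquad|\det L_i|=\rho,\qquad A_iF_i(Q)\subset F(Q),$$
and
$$F_*(\mathbf 1_{Q\setminus\mathcal G_F}|\omega|\,dy)\le\sum_i(A_i)_*[F_i,\omega_i],\qquad(A_i)_*[F_i,\omega_i]\le\tau^{-1}[F,\omega].\tag{3.2}$$

*Proof.* Divide $Q$ into $\tau^{-k}$ cubes of side $\tau$. On each such cube $Q_0$, let $P$ be the Taylor polynomial of $F$ of degree $r-1$ at its centre. By (T1), $|T_F-T_P|\le C\tau^{r-d}$ on $Q_0$. Thus $Q_0\setminus\mathcal G_F$ is contained in
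$$X=\{y\in Q_0:T_P(y)\le(C+1)\tau^{r-d}\},$$
and $T_F\le C'\tau^{r-d}$ on $X$. By the Tarski–Seidenberg theorem, $X$ is semialgebraic of bounded complexity.

Discard $X$ if it is a null set. Otherwise cover it by Yomdin–Gromov maps $\Psi$. Divide the domain of each $\Psi$ into cubes of side $\tau$, obtaining maps $\varphi(z)=\Psi(z_0+\tau z)$ on $Q$. In total there are at most $C\tau^{-2k}\le\tau^{-2k-1}$ such maps. Their images cover $Q\setminus\mathcal G_F$ up to a null set.

Fix one of them, $\varphi_i$, and let $\tilde F=F\circ\varphi_i$. Then $|\partial^\alpha\tilde F|\le C\tau^{|\alpha|}$ for $|\alpha|\le r$. By (T2), $T_{\tilde F}\le C\tau^{r-d}$. The Taylor polynomial $\tilde P$ of $\tilde F$ of degree $r-1$ at $z_*$ satisfies $\|\tilde F-\tilde P\|_r\le C\tau^r$. By (T1), $T_{\tilde P}\le C\tau^{r-d}$ on $Q$. Lemma 3.1 now gives a unit vector $e$ such that
$$\|e\cdot(\tilde F-\tilde F(z_*))\|_r\le C\tau^{r/d-1}=C\tau\rho.$$
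We also have $\|\tilde F-\tilde F(z_*)\|_r\le C\tau$.

Let $L_i$ multiply $e$ by $\rho$ and fix $e^\perp$. Set
$$A_ix=\tilde F(z_*)+L_ix,\qquad F_i=A_i^{-1}\circ\tilde F,\qquad\omega_i=(\omega\circ\varphi_i)\det D\varphi_i .$$
Then $\|F_i\|_r\le C\tau\le1$ and $\|\omega_i\|_r\le C\tau^k\le1$.

By the area formula, $(A_i)_*[F_i,\omega_i]=F_*(n_i|\omega|\,dy)$. Here $n_i(y)$ counts the points of $\varphi_i^{-1}(y)$ at which $\det D\varphi_i\ne0$. These points are isolated in a fibre of bounded complexity, so $n_i\le C\le\tau^{-1}$. By Sard's theorem, $n_i\ge1$ almost everywhere on $\varphi_i(Q)$. This proves (3.2). ∎

The remaining part of the measure is covered by curves. Constants $C_\tau$ may also depend on $\tau$, $J$ and $\varepsilon_0$.

**Lemma 3.3.** If $\|F\|_r\le1$, then
$$F_*(\mathbf 1_{\mathcal G_F}dy)\le\int_\Omega\mu_{b_\alpha+L_\alpha\gamma_\alpha}\,d\pi(\alpha),$$
where $\gamma_\alpha\in\mathcal N(J,\varepsilon_0)$ and $\pi(\Omega)+|b_\alpha|+\|L_\alpha^{-1}\|\le C_\tau$.

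*Proof.* Extend $F$ to $\mathbb R^k$ with $C^{r-1}$ norm at most $C$. Let $y_0\in\mathcal G_F$. Let $y_0+c(s)$ be a polynomial curve of degree at most $d$ attaining $T_F(y_0)$, and put $g_y(s)=F(y+c(s))$. There is a radius $\kappa>0$, depending only on $k,d,r,\tau$, such that
$$|\det(g_y'(0),\dots,g_y^{(d)}(0))|\ge\tau^{r-d}/2\quad\text{for }y\in B(y_0,2\kappa).$$

For small $l>0$, let $L_y$ be the matrix with columns $l^jg_y^{(j)}(0)$, $1\le j\le d$. Then $\|L_y^{-1}\|\le C_\tau l^{-d}$. Taylor's theorem gives
$$g_y(ls)=F(y)+L_y\gamma_\circ(s)+R_y(s),\qquad\|R_y\|_{C^J[-1,1]}\le Cl^{d+1}.$$
So $g_y(ls)=F(y)+L_y\gamma_y(s)$, with $\|\gamma_y-\gamma_\circ\|_{C^J}\le C_\tau l$. Fix $l$ so small that this is less than $\varepsilon_0$ and that $|c(ls)|\le\kappa$ for $|s|\le1$.

For $f\ge0$, translation invariance of Lebesgue measure gives
$$\int_{B(y_0,\kappa)}f(F(y))\,dy\le\int_{B(y_0,2\kappa)}\int f(g_y(ls))\,\chi(s)\,ds\,dy .$$
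It remains to cover $\mathcal G_F$ by $O(\kappa^{-k})$ balls $B(y_0,\kappa)$ with $y_0\in\mathcal G_F$. ∎

### 3.3. Proof of Theorem 5

We may assume that $\sigma=\Gamma_*(\psi\,dy)$. Choose $r\ge J+1$ so large that $q'=qr/(r+k)$ satisfies
$$(r/d-2)(q'-\theta)/d>2k+2.$$
Then
$$\tau^{-(2k+2)}\rho^{(q'-\theta)/d}<1.\tag{3.3}$$
Cut the parameter domain into small cubes and rescale them. This writes $\sigma$ as a finite sum of translates of measures $[F_0,\omega_0]$, with $(F_0,\omega_0)$ normalized. Each summand satisfies $(S_q)$, so we may assume $\sigma=[F_0,\omega_0]$.

Apply Lemma 3.2 repeatedly, composing the affine maps. Generation $n$ consists of at most $\tau^{-(2k+1)n}$ triples $(A,F,\omega)$. Writing $L$ for the linear part of $A$, each triple satisfies
$$\|L\|\le1,\qquad|\det L|=\rho^n,\qquad AF(Q)\subset F_0(Q),\qquad A_*[F,\omega]\le\tau^{-n}\sigma .$$
In particular $|A(0)|\le2$.

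Let $\delta=1/\|L^{-1}\|$, so that $\delta\le\rho^{n/d}$. Since $|F|\le1$, the set $AF(Q)$ lies within distance $\delta$ of a hyperplane. By $(S_q)$,
$$\int_Q|\omega|\lesssim\tau^{-n}\delta^q.\tag{3.4}$$

Taylor's theorem and equivalence of norms for polynomials, applied on subcubes of side $l\le1$, give $\sup|\omega|\le C(l^{-k}\int_Q|\omega|+l^r)$. Taking $l=(\int_Q|\omega|)^{1/(r+k)}$ and using (3.4), we obtain
$$\sup|\omega|\lesssim\tau^{-n}\delta^{q'}.\tag{3.5}$$

By (3.4), the total mass of generation $n$ is $\lesssim\tau^{-(2k+2)n}\rho^{nq/d}$. This tends to zero by (3.3). Iterating (3.2) therefore yields
$$\sigma\le\sum_{n\ge0}\ \sum_{(A,F,\omega)\text{ in generation }n}\sup|\omega|\cdot A_*F_*(\mathbf 1_{\mathcal G_F}\,dy).$$

Apply Lemma 3.3 to each term. The resulting translations $A(b_\alpha)$ are uniformly bounded. The resulting matrices satisfy $\|(LL_\alpha)^{-1}\|\le C_\tau/\delta$. By (3.5), one triple of generation $n$ contributes
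$$\lesssim\tau^{-n}\delta^{q'-\theta}\le\tau^{-n}\rho^{n(q'-\theta)/d}$$
to the second integral in Theorem 5. The sum over all triples converges by (3.3). ∎

## 4. A uniform estimate for translated curves

A curve on $[-1,1]$ is *nondegenerate* if $\det(\gamma',\dots,\gamma^{(d)})$ never vanishes. We use two known theorems.

**Maximal theorem** [GOS, Theorem 1.1]. *Let $\gamma$ be smooth and nondegenerate, and let $0\le a\in C_c^\infty(-1,1)$. Then $M_{\gamma_*(a\,ds)}$ is bounded on $L^p(\mathbb R^d)$ for $p>d$.*

**Local smoothing** [KLO, §2]. *Suppose $\|\gamma\|_{C^{3d+1}}\le B$ and $|\det(\gamma',\dots,\gamma^{(d)})|\ge1/B$. Let $a\in C_c^\infty(-1,1)$ with $\|a\|_{C^1}\le B$, and let $\beta$ be smooth and supported in $\{1/2\le|\xi|\le2\}$. For $p\ge4d-2$, $\varepsilon>0$ and dyadic $\lambda\ge1$,*
$$\Big\|\int\beta(D/\lambda)f(x-t\gamma(s))\,a(s)\,ds\Big\|_{L^p(\mathbb R^d\times[1,2])}\le C(B,\beta,p,\varepsilon)\,\lambda^{-2/p+\varepsilon}\|f\|_p.\tag{4.1}$$

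We need a form of the maximal theorem that is uniform in the curve and has nearly sharp dependence on translations. A planar estimate of this kind is used in [IKM].

**Proposition 6.** For $p>d$ there are $J\ge3d+1$, $\varepsilon_0>0$ and $C$ such that, for all $\gamma\in\mathcal N(J,\varepsilon_0)$ and $b\in\mathbb R^d$,
$$\|M_{\mu_{\gamma+b}}\|_{L^p\to L^p}\le CR^{1/p}\log(2R),\qquad R=1+|b|.$$

Fix exponents $d<p_-<p<p_+$ with $p_+\ge4d-2$. For $0<\delta\le1/2$, let $\mathcal W_\delta$ be the set of measurable $w:\mathbb R^d\times[1,2]\to[0,1/\delta]$ with $\int_1^2w(x,t)\,dt\le1$ for every $x$. Let $K(\nu)\in[0,\infty]$ be the least constant such that
$$\iint\big(\mathcal A_t^\nu f(x-tb)\big)^{p_-}w(x,t)\,dx\,dt\le K(\nu)\,(1+|b|)\log(1/\delta)\,\|f\|_{p_-}^{p_-}$$
for all $b$, all $\delta$, all $w\in\mathcal W_\delta$ and all continuous $f\ge0$.

The quantity $K$ is monotone in $\nu$, and $K(m\nu)=m^{p_-}K(\nu)$. If $Ay=Ly+y_0$ is invertible, then
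$$\mathcal A^\nu_tf(x-tb)=\mathcal A_t^{A_*\nu}(f\circ L^{-1})\big(Lx-t(Lb-y_0)\big).$$
Consequently
$$K(\nu)\le(1+\|L\|+|y_0|)\,K(A_*\nu).\tag{4.2}$$

The next lemma averages over directions, as in Marstrand's projection theorem. Harris [H] uses a related device for Schrödinger maximal estimates.

**Lemma 4.1.** If $\gamma$ is smooth and nondegenerate and $\mu=\gamma_*(ds|_{[-1/2,1/2]})$, then $K(\mu)<\infty$.

*Proof.* Let $\mu^a$ be the translate of $\mu$ by $a\in\mathbb R^d$. By the maximal theorem, the norm of $M_{\mu^a}$ on $L^{p_-}$ is finite for every $a$. By Fatou's lemma it is lower semicontinuous in $a$. So it is bounded by some $C_0$ on a measurable set $E\subset B(0,1)$ with $|E|>0$.

Given $b$, $\delta$ and $w$, put $\Lambda=(1+|b|)\log(1/\delta)$ and
$$v(x,t)=w(x+tb,t),\qquad V(x,t,a)=\int_1^2v(x+(t-s)a,s)\,ds .$$
Then
$$\int_{|a|\le1}V(x,t,a)\,da=\int_1^2\int_{|y-x|\le|t-s|}\frac{w(y+sb,s)}{|t-s|^d}\,dy\,ds .$$
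The region $|t-s|\le\delta$ contributes $O(1)$, because $w\le1/\delta$. For dyadic $l$, the set $\{y+sb:|y-x|\le l,\ |s-t|\le l\}$ has measure $\lesssim(1+|b|)l^d$. Since $\int w(z,s)\,ds\le1$ for each $z$, the region $l/2\le|t-s|\le l$ contributes $O(1+|b|)$.

The whole integral is therefore at most $C_1\Lambda$. Put $T=2C_1\Lambda/|E|$. For each $(x,t)$, Chebyshev's inequality gives $|\{a\in E:V(x,t,a)\le T\}|\ge|E|/2$. Hence
$$\iint(\mathcal A_t^\mu f)^{p_-}v\,dx\,dt\le\frac2{|E|}\int_E\iint(\mathcal A_t^\mu f)^{p_-}\,v\,\mathbf 1_{V\le T}\,dx\,dt\,da .$$

Fix $a\in E$ and substitute $x=z-ta$. Then $\mathcal A^\mu_tf(z-ta)\le M_{\mu^a}f(z)$, and $V=\int_1^2v(z-sa,s)\,ds$ no longer depends on $t$. Integrating first in $t$ bounds the inner double integral by
$$T\|M_{\mu^a}f\|_{p_-}^{p_-}\le TC_0^{p_-}\|f\|_{p_-}^{p_-}.$$
Since $T\lesssim\Lambda$, the lemma follows. ∎

**Lemma 4.2.** There are $J$ and $\varepsilon_0>0$ such that $K(\mu_\gamma)\le1/\varepsilon_0$ for every smooth $\gamma\in\mathcal N(J,\varepsilon_0)$.

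*Proof.* Suppose not. We glue a sequence of bad curves into a single curve.

Fix disjoint intervals $[s_j-r_j,s_j+r_j]\subset[-1/2,1/2]$, $j\ge d$. There are invertible affine maps $A_j$, with linear parts $L_j$, such that $\gamma_\circ(s_j+r_js)=A_j\gamma_\circ(s)$. Take $\tilde\chi\in C_c^\infty(-1,1)$ equal to $1$ on $\operatorname{supp}\chi$.

For any numbers $\varepsilon_j>0$, our assumption provides smooth curves $\gamma_j\in\mathcal N(j,\varepsilon_j)$ with $K(\mu_{\gamma_j})>1/\varepsilon_j$. Define
$$\gamma(s)=\gamma_\circ(s)+\sum_{j\ge d}\big[\tilde\chi\,L_j(\gamma_j-\gamma_\circ)\big]\Big(\frac{s-s_j}{r_j}\Big).$$
If the $\varepsilon_j$ are small enough, the $j$-th term has $C^j$ norm at most $c\,2^{-j}$, with $c$ as small as we wish. Then $\gamma$ is smooth and nondegenerate.

On $\operatorname{supp}\chi$ we have $\gamma(s_j+r_js)=A_j\gamma_j(s)$. With $\mu$ as in Lemma 4.1, it follows that $(A_j)_*\mu_{\gamma_j}\le r_j^{-1}\|\chi\|_\infty\,\mu$. By (4.2),
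$$1/\varepsilon_j<K(\mu_{\gamma_j})\le C_jK(\mu),$$
where $C_j$ does not depend on the sequence $(\varepsilon_i)$. If we also require $\varepsilon_j\le1/(jC_j)$, then $K(\mu)=\infty$. This contradicts Lemma 4.1. ∎

**Proof of Proposition 6.** Take $J$ and $\varepsilon_0$ from Lemma 4.2. Increase $J$ and decrease $\varepsilon_0$ so that $J\ge3d+1$ and (4.1) holds uniformly for smooth curves in $\mathcal N(J,\varepsilon_0)$. By approximation and Fatou's lemma, we may assume that $\gamma$ is smooth.

Choose $\beta$ as in (4.1) with $\sum_{\lambda\in2^{\mathbb Z}}\beta(\xi/\lambda)^2=1$ for $\xi\neq0$, and let $P_\lambda=\beta(D/\lambda)$. Write $\mathcal A_t=\mathcal A_t^{\mu_{\gamma+b}}$. Let $m_p(\lambda)$ be the norm on $L^p$ of the operator $f\mapsto\sup_{1\le t\le2}|\mathcal A_tP_\lambda f|$.

*The estimate at $p_-$, for $\lambda\ge1$.* Let $\delta=1/(2R\lambda)$ and $f^*(x)=\sup_{|z|\le C/\lambda}|P_\lambda f(x+z)|$. Then $\|f^*\|_{p_-}\lesssim\|f\|_{p_-}$, and
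$$|\mathcal A_tP_\lambda f(x)|\le\mathcal A_{t'}f^*(x)\quad\text{whenever }|t-t'|\le\delta.$$
Linearize the supremum by a measurable function $t(x)$. Take $w(x,\cdot)=\delta^{-1}\mathbf 1_{I(x)}$, where $I(x)\subset[1,2]$ is an interval of length $\delta$ containing $t(x)$. Lemma 4.2 gives
$$m_{p_-}(\lambda)\lesssim(R\log(2R\lambda))^{1/p_-}.$$

*The estimate at $p_+$, for $\lambda\ge1$.* For any exponent $e>1$,
$$\sup_{[1,2]}|u|^e\le\int_1^2|u|^e+e\int_1^2|u|^{e-1}|u'|.\tag{4.3}$$
Up to the translation $x\mapsto x-tb$, the function $\partial_t\mathcal A_tP_\lambda f$ is $R\lambda$ times a sum of $d$ expressions of the form in (4.1). Their amplitudes are $\chi(s)(\gamma_i(s)+b_i)/R$ and their multipliers are $-i\xi_i\beta(\xi)$. So (4.1), (4.3) and Hölder's inequality give
$$m_{p_+}(\lambda)\lesssim(R\lambda)^{1/p_+}\lambda^{-2/p_++\varepsilon}.$$

Take $\varepsilon<1/p_+$ and interpolate the two estimates. For some $\eta>0$,
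$$m_p(\lambda)\lesssim R^{1/p}\log(2R)\,\lambda^{-\eta}\qquad(\lambda\ge1).$$
For $1/R\le\lambda\le1$, inequality (4.3) and the trivial $L^p$ bound for $\mathcal A_t$ give $m_p(\lambda)\lesssim(R\lambda)^{1/p}$. Therefore
$$\sum_{\lambda\ge1/R}m_p(\lambda)\lesssim R^{1/p}\log(2R).\tag{4.4}$$

*All dilations.* For $t\in[2^n,2^{n+1}]$, write $f=f_n+\sum_{\lambda\ge1/R}P_{2^{-n}\lambda}^2f$. Here $f_n$ is the convolution of $f$ with a fixed Schwartz function, dilated to scale $\approx2^nR$ and normalized in $L^1$. Since $|t(\gamma(s)+b)|\lesssim2^nR$, the term $|\mathcal A_tf_n|$ is at most a constant times the Hardy–Littlewood maximal function of $f$.

For each $\lambda\ge1/R$, scaling and $p\ge2$ give
$$\Big\|\sup_n\sup_{2^n\le t\le2^{n+1}}|\mathcal A_tP^2_{2^{-n}\lambda}f|\Big\|_p\le m_p(\lambda)\Big(\sum_n\|P_{2^{-n}\lambda}f\|_p^p\Big)^{1/p}\lesssim m_p(\lambda)\|f\|_p .$$
Summing in $\lambda$ with (4.4) completes the proof. ∎

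## 5. Proofs of the positive results

**Proof of Theorem 3.** Choose $\theta$ with $1/p<\theta<q$. Apply Theorem 5 with the $J$ and $\varepsilon_0$ of Proposition 6. Linear maps commute with dilations, so the maximal operators of $\mu_{b+L\gamma}$ and $\mu_{\gamma+L^{-1}b}$ have the same norm on $L^p$. Positivity, Minkowski's inequality and Proposition 6 give
$$\|M_\sigma\|_{L^p\to L^p}\lesssim\int_\Omega(1+|L_\alpha^{-1}b_\alpha|)^\theta\,d\pi\lesssim\int_\Omega(1+\|L_\alpha^{-1}\|)^\theta\,d\pi<\infty.\qquad∎$$

**Proof of Corollary 4(a).** Take a Schwartz function $\zeta\ge\mathbf 1_{[-1,1]}$ whose Fourier transform has compact support. For every unit vector $e$ and every $a\in\mathbb R$,
$$\sigma\{|e\cdot x-a|\le\delta\}\le\int\zeta\Big(\frac{e\cdot x-a}\delta\Big)d\sigma\lesssim\delta\int_{|v|\le C/\delta}|\widehat\sigma(ve)|\,dv\lesssim\delta^q .$$
So $(S_q)$ holds. Since $1/q\ge d$, Theorem 3 applies for all $p>1/q$. ∎

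**Proof of Corollary 4(b).** By a partition of unity, it suffices to treat $\psi$ supported in a small neighbourhood of an arbitrary point $x_0\in S$.

Suppose $x_0$ is not transversal. Then [LLOO, Theorem 1.3] states that, for analytic $S$ and $\psi$ with sufficiently small support about $x_0$, the operator $M_\sigma$ is bounded on $L^p$ for all $p>2$.

Suppose $x_0$ is transversal. Write $S$ locally as the graph of an analytic function $\Phi$ over its tangent plane at $x_0$. This plane misses the origin, so $(H_p)$ says that $|\Phi|^{-1/p}$ is locally integrable. In particular $\Phi\not\equiv0$. By the sublevel set asymptotics for analytic functions [G1, (1.3)], there are $\eta>0$ and an integer $m\ge0$ such that, on small neighbourhoods of the point,
$$|\{|\Phi|<\delta\}|\approx\delta^\eta|\log\delta|^m .$$
Integrability of $|\Phi|^{-1/p}$ forces $\eta>1/p$.

Greenblatt's theorem [G1, Theorem 1.1], at exponent $2$, states that convolution with $\sigma$ maps $L^2$ to the Sobolev space $L^2_q$ for every $0<q<\min(\eta,1/d)$, provided $\psi$ has sufficiently small support. Equivalently, $|\widehat\sigma(\xi)|\lesssim(1+|\xi|)^{-q}$. Since $p>d$ and $\eta>1/p$, we can choose such a $q$ with $q>1/p$. Part (a) then shows that $M_\sigma$ is bounded on $L^p$. ∎
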